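\documentclass[11pt,a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\oo}{\mathcal O}
\newcommand{\of}{\omega_f}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\newcommand{\Mb}{\overline{\mathcal M}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title{The slope inequality and the cotangent bundle\\ of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
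\maketitle

\begin{abstract}
We prove that the cotangent bundle of the moduli space of stable pointed curves becomes nef after extracting tame roots of order at least $6$ along the boundary, and that with roots of order at least $7$ no rational or elliptic curve is left. These numbers depend neither on the genus nor on the characteristic, and they are optimal. The proof combines the slope inequality with a weighted form of Bogomolov's inequality. In genus at least $5$ it also gives a canonical class inequality, valid in every characteristic, which counts only the fibres having a node of thickness at most $3$.
\end{abstract}

\section*{Introduction}

Let $f\colon X\to B$ be a family of stable curves of genus $g\geq 2$, with smooth general fibre, over a curve of genus $b$. Near a node $z$ of a fibre, $X$ has equation $xy=t^{e_z}$, and $e_z$ is called the thickness of $z$. The slope inequality of Xiao \cite{X} and Cornalba-Harris \cite{CH} bounds $K_f^2$ from below:
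\begin{equation}\label{slope}
K_f^2\geq \frac{g-1}{2g+1}\sum_z e_z .
\end{equation}
Stoppino \cite{St} derived it from Geometric Invariant Theory in all cases, the hyperelliptic one included. It holds in every characteristic \cite{Mor1,SSZ}.

Over $\C$ there is a bound in the opposite direction. When the canonical class of $X$ is nef, Miyaoka's inequality reads $K_f^2\leq (2g-2)(2b-2)+3\sum 1/e_z$ (see \cite{Tan}). Comparing the two, one sees that thick nodes force the base to be hyperbolic. This comparison breaks down in positive characteristic, where Miyaoka's inequality is false. Its classical substitute is the inequality of Szpiro \cite{Sz},
\begin{equation}\label{szpiro}
K_f^2\leq 4g(g-1)(2b-2+s),
\end{equation}
which holds when the Kodaira-Spencer class is not zero, $s$ being the number of singular fibres. Together with (\ref{slope}), it excludes rational and elliptic bases when all the thicknesses exceed $4g(2g+1)$. Hodge theory, which underlies complex hyperbolicity results such as \cite{Br}, is not available either. Indeed the pencils of Moret-Bailly \cite{MB} are rational curves in the moduli space of genus $2$ with arbitrarily high abelian level structure.

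In this paper we show that the slope inequality, together with Bogomolov's inequality, is enough, and that it controls the whole cotangent bundle of the moduli space. Let $Y$ be a tame cover of $\Mb_{g,r}$ obtained locally by extracting roots, of order at least $n$, of the equations of the boundary (Definition \ref{kummer}). Our main result (Theorem \ref{main}) says that, for every $g$ and $r$ and in every characteristic,
\begin{itemize}
\item if $n\geq 6$, the cotangent bundle of $Y$ is nef;
\item if $n\geq 7$, there are no rational or elliptic curves on $Y$.
\end{itemize}
These are the thresholds of the modular curves $X(n)$, and they are optimal in every positive genus (Remark \ref{optimal}). To our knowledge the first statement is new over $\C$ as well. For curves that meet the interior of $Y$, order $4$ is enough when $g\geq 5$. In the same range we prove that
$$K_f^2\leq 48(g-1)^2(2b-2+s'),$$
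under the hypothesis of (\ref{szpiro}), where $s'$ counts only the fibres containing a node of thickness at most $3$ (Corollary \ref{canonical}).

The idea is the following. A quotient line bundle of the cotangent bundle along a curve defines an extension of rank two on the corresponding fibred surface. We compute its Chern classes after substituting $x=u^{e}$, $y=v^{e}$ at each node, as in the theory of twisted curves \cite{AV}. A node of thickness $e$ then contributes a multiple of $1/e$. If the extension is strongly semistable on the general fibre, we apply the relative Bogomolov inequality \cite{Mor2}. If it is not, we obtain a divisor through the nodes, as in Reider's method \cite{Re}, and the Hodge index theorem shows that this divisor has large canonical degree. For the cotangent bundle of the surface itself, the use of stability on the general fibre goes back at least to Kim \cite{Kim}. Our argument never uses the closedness of differential forms. This is why it applies to every quotient and in every characteristic.

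We do not settle the question behind this work, namely whether $\Mb_g$ itself is non-uniruled in positive characteristic for large $g$, as it is over $\C$ \cite{HM}. Using the recent theorem of Bakker and Grushevsky \cite{BG}, we show only that a rational curve through a general point of the stack must have a Kodaira-Spencer map of rank $O(g/\log g)$ (Proposition \ref{levelone}).

Section \ref{method} contains the weighted Bogomolov inequality. In Section \ref{bounds} we combine it with the slope inequality. The applications to moduli are in Section \ref{moduli}.

\section{Bogomolov's inequality with weights}\label{method}

We work over an algebraically closed field $k$ of characteristic $p\geq 0$. A \emph{stable fibration of type $(g,r)$} is a family $f\colon X\to B$ of stable $r$-pointed curves of genus $g$ over a smooth projective curve, with smooth general fibre. Let $\Sigma$ be the sum of the marked sections, and set
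$$L=\of(\Sigma),\qquad m=2g-2+r,\qquad \delta=\sum_z e_z .$$
Here $z$ runs over the nodes of the fibres, and $\widehat\oo_{X,z}=k[[x,y,t]]/(xy-t^{e_z})$, where $t$ is a parameter on $B$. The number $L^2$ is the degree on $B$ of the class $\kappa$ of $\Mb_{g,r}$. In every characteristic $\kappa$ is ample and the classes $\psi_i$ are nef \cite{Co,Ke}. In particular $L^2\geq 0$, with strict inequality if the moduli map is not constant.

The surface $X$ has only rational double points, so it is $\Q$-factorial. At a node $z$, consider the finite map
\begin{equation}\label{uv}
\Spec k[[u,v]]\longrightarrow \Spec\widehat\oo_{X,z},\qquad x=u^{e_z},\quad y=v^{e_z},\quad t=uv .
\end{equation}
For a $\Q$-divisor $D$ on $X$, we write $w_z(D)$ for the multiplicity at the origin of its pull-back under (\ref{uv}).

If $D$ has degree $d$ on the fibres, then $D-(d/m)L$ has degree zero on them. The Hodge index theorem therefore gives
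\begin{equation}\label{hodge}
D^2\leq \frac{2d}{m}\,L\cdot D-\frac{d^2}{m^2}\,L^2 .
\end{equation}

\begin{defi}\label{weights}
A \emph{system of weights} $a$ is a choice of an integer $0\leq a_z\leq e_z$ for each node. Let $\I_a\subseteq\oo_X$ be the ideal that equals $(x,y,t^{a_z})$ at each node $z$ and is trivial elsewhere. We set
$$\V_a=f_*(\of\otimes L\otimes \I_a).$$
\end{defi}

\begin{rem}\label{meaning}
The bundle $\V_0$ is the pull-back of the logarithmic cotangent bundle of $\Mb_{g,r}$. Let $q_z$ be the local coordinate on $\Mb_{g,r}$ that smooths the node $z$; it pulls back to a unit times $t^{e_z}$. The residue along $q_z=0$ is the restriction to the subscheme $x=y=0$. Hence $\V_a\subseteq \V_0$ consists of the forms in which the coefficient of each $dq_z/q_z$ is divisible by $t^{a_z}$.
\end{rem}

\subsection{The theorem}

A vector bundle on a smooth curve is \emph{strongly semistable} if all its Frobenius pull-backs are semistable; when $p=0$ this just means semistable. The property is preserved by pull-back under finite maps. We shall use the following result of Moriwaki (\cite{Mor2}; see Section 7 there for $p>0$).

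\begin{teo}[Relative Bogomolov inequality]\label{bog}
Let $S$ be a smooth projective surface fibred over a curve, with smooth connected general fibre. If $\E$ is a bundle of rank two on $S$ which is strongly semistable on the geometric generic fibre, then $c_1(\E)^2\leq 4c_2(\E)$.
\end{teo}

The weighted version needs no stability assumption.

\begin{teo}\label{weighted}
Let $f$ be a stable fibration, $a$ a system of weights, $Q$ a line bundle on $B$, and $\xi\colon\V_a\to Q$ a non-zero map. Then there are integers $0\leq\alpha_z\leq a_z$, a rational number $d$ with
$$\min\{1,m/4\}\leq d\leq m/2,$$
and an effective $\Q$-divisor $D$ on $X$ with $w_z(D)\geq \alpha_z$ for every $z$, such that
\begin{equation}\label{key}
d\deg Q+\sum_z\frac{\alpha_z^2}{e_z}\ \geq\ \Bigl(1-\frac{2d}{m}\Bigr)L\cdot D+\frac{d^2}{m^2}\,L^2 .
\end{equation}
If $d<m/4$, then $D$ is an integral divisor of degree $d$ on the generic fibre $C$, and $\xi$ vanishes on $H^0(C,\omega_C\otimes L(-D))$.
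\end{teo}

\begin{proof}
We also write $Q$ for its pull-backs to surfaces over $B$. The proof has four steps.

\smallskip
\noindent\emph{(1) The extension and its local form.}
By relative duality,
$$\Ext^1_X(L\otimes\I_a,Q)=\Hom\bigl(Rf_*(\of\otimes L\otimes\I_a),Q\bigr).$$
A complex on a smooth curve is the sum of its shifted cohomology sheaves, so the right hand side maps onto $\Hom(\V_a,Q)$. Lift $\xi$, and restrict the resulting extension to the complement $X^\circ$ of the nodes. We obtain
\begin{equation}\label{ext}
0\to Q\to\E\to L\to 0 \qquad\mbox{on } X^\circ .
\end{equation}
On the generic fibre its class is Serre dual to $\xi$, so it does not split there.

Fix a node $z$, and write $R=\widehat\oo_{X,z}$, $e=e_z$ and $I=(x,y,t^{a_z})$. On the punctured spectrum of $R$, the extension (\ref{ext}) has a class in $H^2_{\mathfrak m}(R)$. This class comes from $\Ext^1_R(I,R)=\Ext^2_R(R/I,R)$, so it is killed by $I$. As $x,y$ is a regular sequence, the elements of $H^2_{\mathfrak m}(R)$ killed by $x$ and $y$ are the \v Cech classes $[h/xy]$ with $h\in R/(x,y)=k[t]/(t^e)$. Such a class is killed by $t^{a_z}$ if and only if $t^{e-a_z}$ divides $h$. Since $xy=t^e$, the local class is a unit times $[t^{-\alpha_z}]$ for some $0\leq \alpha_z\leq a_z$. The value $\alpha_z=0$ corresponds to the zero class.

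Let $R'$ be a normal local domain, finite over $R$ and containing elements $u,v$ as in (\ref{uv}). Put $\alpha=\alpha_z$. Over $R'$ the class becomes a unit times $[1/u^\alpha v^\alpha]$, which is the class of the Koszul sequence
\begin{equation}\label{koszul}
0\to R'\to R'\oplus R'\to (u^\alpha,v^\alpha)\to 0 .
\end{equation}
So the pull-back of $\E$ extends to a free $R'$-module, whose image in $L$ is $(u^\alpha,v^\alpha)L$.

\smallskip
\noindent\emph{(2) Chern classes.}
The functions $x,y$ can be chosen on an \'etale neighbourhood of $z$, so $u,v$ are algebraic over $k(X)$. Let $X'$ be the normalisation of $X$ in a finite normal extension of $k(X)$ containing the function fields of these neighbourhoods and the elements $u,v$, for all the nodes. Call $N$ its degree. The points of $X'$ over a given node are conjugate, so all their completed local rings are rings $R'$ as above. Hence the pull-back of (\ref{ext}) extends to
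$$0\to Q\to\E'\to L\otimes\I_Z\to 0,$$
where $\E'$ is locally free on $X'$, and $Z$ is defined over $z$ by $(u^{\alpha_z},v^{\alpha_z})$. The ideal $(x,y)=(u^{e_z},v^{e_z})$ has total colength $Ne_z$ at the points over $z$. So $Z$ has length $N\alpha_z^2/e_z$ there. Setting $\nu=\sum\alpha_z^2/e_z$, we find
\begin{equation}\label{chern}
c_1(\E')^2=N(L^2+2m\deg Q),\qquad c_2(\E')=N(m\deg Q+\nu).
\end{equation}
After enlarging the field extension, we may assume that a resolution $S$ of $X'$ has smooth general fibre over the Stein factorisation of $S\to B$. Let $\pi\colon S\to X$ be the natural map and $\E_S$ the pull-back of $\E'$.

\smallskip
\noindent\emph{(3) Suppose $\E$ is strongly semistable on the geometric generic fibre.}
Theorem \ref{bog}, applied to $\E_S$, and (\ref{chern}) give
$$\frac m2\deg Q+\nu\geq \frac{L^2}{4}.$$
This is (\ref{key}) with $d=m/2$. The coefficient of $L\cdot D$ vanishes, and we can take for $D$ a large multiple of the sum of the singular fibres.

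\smallskip
\noindent\emph{(4) Suppose it is not.}
For a power $q$ of $p$, let $\E^{(q)}$ be the pull-back of $\E$ by the corresponding power of the absolute Frobenius. Take the least $q$ for which $\E^{(q)}$ is unstable on the generic fibre; if $p=0$, then $q=1$. Let $\A\subset\E^{(q)}$ be the saturated invertible subsheaf on $X^\circ$ that destabilises it. Its degree on the fibres exceeds $qm/2$, so the map $\A\to L^{q}$ is not zero. Let $qD$ be the divisor of this map, closed up in $X$, and let $d$ be the degree of $D$ on the fibres. Then $D$ is effective and $d<m/2$.

If $q=1$, then $d\geq 1$, because (\ref{ext}) does not split on the generic fibre. If $q>1$, Cartier descent and the minimality of $q$ show that the canonical connection on the geometric generic fibre does not preserve $\A$ (cf.~\cite{SB}). So there is a non-zero map from $\A$ to $(\E^{(q)}/\A)\otimes\omega$ on that fibre, and
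$$q(m-2d)\leq 2g-2\leq m .$$
Hence $d\geq m/4$. In particular $d<m/4$ forces $q=1$. In that case $L(-D)\to L$ lifts to $\E$, so the extension class dies in $H^1(C,L^{-1}(D))$. By Serre duality, this is the last assertion of the theorem.

Now pull back to $R'=k[[u,v]]$. By (\ref{koszul}), $\E^{(q)}$ extends to a free module whose image in $L^q$ is $(u^{q\alpha_z},v^{q\alpha_z})L^q$. The saturation of $\A$ in this module is free of rank one. The image of a generator is an equation of the pull-back of $qD$. Therefore $w_z(D)\geq\alpha_z$.

Finally, let $\A_S\subset\E_S^{(q)}$ be the saturated invertible subsheaf induced by $\A$. Its class is $q\pi^*(L-D)+T$, where the $\Q$-divisor $T$ is contracted by $\pi$. As $T^2\leq 0$,
$$q^2c_2(\E')\geq \A_S\cdot\bigl(c_1(\E_S^{(q)})-\A_S\bigr)\geq q^2N\,(L-D)\cdot(Q+D).$$
By (\ref{chern}), this says that
$$d\deg Q+\nu\geq L\cdot D-D^2 ,$$
and (\ref{key}) follows from (\ref{hodge}).
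\end{proof}

\section{Bounds for fibrations with thick nodes}\label{bounds}

We now bound from below the two terms on the right hand side of (\ref{key}). The first lemma says that a divisor passing through many nodes has large degree.

\begin{lem}\label{degree}
Let $f$ be a stable fibration and $D$ an effective $\Q$-divisor on $X$. Then
$$L\cdot D\geq c\sum_z w_z(D),\qquad\mbox{where}\quad c=\min\Bigl\{\frac13,\frac{m}{2m+4}\Bigr\}.$$
In particular $c\geq 1/4$ if $m\geq 2$, and $c=1/3$ if $m\geq 4$.
\end{lem}

\begin{proof}
We may assume that $D$ is an integral curve. If it is a marked section, both sides vanish.

Suppose that $D$ is a component of a fibre, of geometric genus $h$, with $\ell$ branches at nodes and $\ell'$ marked points. Each branch pulls back to a coordinate axis under (\ref{uv}), so $\sum w_z(D)=\ell$. By stability,
$$L\cdot D=2h-2+\ell+\ell'\geq\max\{1,\ell-2\}\geq \ell/3 .$$

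Suppose now that $D$ is horizontal and not marked. Consider a branch of $D$ at a node, and let $i$ and $j$ be the orders of $x$ and $y$ along it. By the projection formula, its pull-back under (\ref{uv}) meets the two axes with multiplicities $i$ and $j$. So it contributes at most $\min\{i,j\}$ to $w_z(D)$.

Make the base change to the normalisation of $D$, which may be inseparable. We get a stable fibration $f_1$, with line bundle $L_1$ and a tautological section $\sigma$, such that $L_1\cdot\sigma=L\cdot D$. At the point corresponding to the branch, $\sigma$ passes through a node of thickness $i+j$. On the minimal resolution it meets the $i$-th curve of a chain of $i+j-1$ curves of square $-2$. Adjunction gives
$$\omega_{f_1}\cdot\sigma+\sigma^2=\sum\frac{ij}{i+j}\geq\frac12\sum_z w_z(D),$$
where the middle sum is over all the branches of $D$ at nodes. Now $\omega_{f_1}\cdot\sigma\leq L_1\cdot\sigma$, because $\sigma$ is not a marked section. Moreover $\sigma^2\leq (2/m)L_1\cdot\sigma$ by (\ref{hodge}). Hence $(1+2/m)L\cdot D\geq\frac12\sum w_z(D)$.
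\end{proof}

The second lemma is the slope inequality with marked points.

\begin{lem}\label{pointed}
Let $f$ be a stable fibration with $m\geq 2$. Then $L^2\geq\delta/6$. If $g\geq 2$, then $L^2\geq\frac{g-1}{2g+1}\,\delta$.
\end{lem}

\begin{proof}
We use standard relations among divisor classes (\cite{ACG}, Chapters XIII, XVII and XIX), which hold in characteristic $p$ by specialisation. In genus $0$ and in genus $1$ respectively,
$$\kappa=\sum_{2\leq j\leq r/2}\frac{(j-1)(r-j-1)}{r-1}\,\delta_j,\qquad\qquad
\kappa=\frac r{12}\,\delta_{\rm irr}+\sum_{|J|\geq 2}(|J|-1)\,\delta_{0,J}.$$
When $m\geq 2$, all the coefficients are at least $1/6$.

For $g\geq 2$ we argue by induction on $r$, the case $r=0$ being (\ref{slope}). Let $f'$ be the stable fibration obtained by forgetting the last point, with invariants $L'$ and $\delta'$. Let $\sigma_1,\dots,\sigma_r$ be the images of the sections on it. Then
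$$L^2=L'^2+\omega_{f'}\cdot\sigma_r+\sum_{i<r}\sigma_i\cdot\sigma_r,\qquad
\delta=\delta'+\sum_{i<r}\sigma_i\cdot\sigma_r .$$
The class $\omega_{f'}$ is the sum of an effective vertical divisor and of the pull-back of the dualising sheaf of the unpointed stable model, which is nef. So $\omega_{f'}\cdot\sigma_r\geq 0$, and the inductive step follows.
\end{proof}

\begin{teo}\label{quotients}
Let $f$ be a stable fibration of type $(g,r)$ and $a$ a system of weights. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $m\geq 2$, and $e_z\geq 6a_z$ for every $z$;
\item[(b)] $g\geq 5$, and $e_z\geq 4a_z$ for every $z$;
\item[(c)] $(g,r)=(1,1)$, and $e_z\geq 7a_z$ for every $z$.
\end{itemize}
Then every line bundle $Q$ on $B$ that receives a non-zero map from $\V_a$ satisfies
\begin{equation}\label{gap}
\deg Q\geq\frac{L^2}{12m^2}.
\end{equation}
If $(g,r)=(1,1)$ and $e_z\geq 6a_z$ for every $z$, we still have $\deg Q\geq 0$.
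\end{teo}

\begin{proof}
In cases (a) and (b), let $\alpha_z$, $d$ and $D$ be given by Theorem \ref{weighted}. Set $\beta=2d/m$ and $A=\sum\alpha_z$. If $e_z\geq na_z$ for every $z$, then $\sum\alpha_z^2/e_z\leq A/n$ and $\delta\geq nA$. As $\beta\leq 1$, inequality (\ref{key}) and Lemma \ref{degree} give
$$d\deg Q\geq \Bigl((1-\beta)c-\frac1n\Bigr)A+\frac{\beta^2}{4}\,L^2 .$$

In case (a) we have $n=6$ and $c\geq 1/4$, and Lemma \ref{pointed} gives $L^2\geq A$. Thus
$$d\deg Q\geq\Bigl(\frac{1-\beta}{4}-\frac16+\frac{3\beta^2}{16}\Bigr)A+\frac{\beta^2}{16}L^2
=\frac{(3\beta-2)^2}{48}\,A+\frac{d^2}{4m^2}\,L^2 .$$
Since $d\geq 1/2$, we obtain (\ref{gap}).

In case (b) we have $n=4$ and $c=1/3$, and Lemma \ref{pointed} gives $L^2\geq 4\delta/11\geq 16A/11$. Thus
$$d\deg Q\geq\Bigl(\frac{1-\beta}{3}-\frac14+\frac{\beta^2}{3}\Bigr)A+\frac{\beta^2}{48}L^2
=\frac{(2\beta-1)^2}{12}\,A+\frac{d^2}{12m^2}\,L^2 .$$
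Here $d\geq 1$, and (\ref{gap}) follows again.

For $(g,r)=(1,1)$ we have $L^2=\delta/12$, and $\V_a$ is a line bundle of degree $\delta/6-\sum a_z$. This degree is non-negative if $e_z\geq 6a_z$ for every $z$. It is at least $\delta/42=2L^2/7$ in case (c).
\end{proof}

\begin{cor}\label{canonical}
Let $f\colon X\to B$ be a stable fibration of type $(g,0)$, with $g\geq 5$ and non-zero Kodaira-Spencer class, over a curve of genus $b$. Let $s'$ be the number of fibres containing a node of thickness at most $3$. Then
$$K_f^2\leq 48(g-1)^2(2b-2+s').$$
\end{cor}

\begin{proof}
Let $S'\subset B$ be the set of the $s'$ points in question. Put $a_z=0$ for the nodes over $S'$, and $a_z=1$ for the others. The differential of the moduli map sends $dq_z/q_z$ to a form with at most a simple pole. By Remark \ref{meaning}, it gives a non-zero map $\V_a\to\omega_B(S')$. Apply case (b) of Theorem \ref{quotients}.
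\end{proof}

\begin{rem}
Nodes of thickness $2$ do have to be counted. For $p\neq 2$ and general constants $c_i$, the equation $y^2=(x^2-t^2)\prod_{i=1}^{2g}(x-c_i)$ defines a stable fibration over $\pr^1$ with non-zero Kodaira-Spencer class, all of whose nodes have thickness $2$. We do not know whether nodes of thickness $3$ have to be counted when $g$ is large and $p>0$.
\end{rem}

\section{The cotangent bundle of the moduli space}\label{moduli}

\begin{defi}\label{kummer}
A \emph{Kummer cover of $\Mb_{g,r}$ of order at least $n$} is a smooth proper Deligne-Mumford stack $Y$ with a morphism to $\Mb_{g,r}$ of the following local form. In \'etale coordinates $q_1,\dots,q_{3g-3+r}$ in which the boundary is $q_1\cdots q_l=0$, the morphism is given by
$$q_i=s_i^{n_i}\quad (i\leq l),\qquad q_i=s_i\quad (i>l),$$
where the integers $n_i\geq n$ are invertible in $k$. The boundary of $Y$ is the inverse image of the boundary of $\Mb_{g,r}$.
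\end{defi}

The basic example is the \emph{root stack of order $n$}, for which all the $n_i$ equal $n$. It is the stack of twisted curves with stabilisers of order $n$ at the nodes \cite{Ch}. The non-abelian level structures of \cite{Lo} and \cite{PdJ} give Kummer covers of $\Mb_g$ which are projective varieties.

If $Y$ is a projective variety, we call $\Omega_Y$ \emph{ample modulo the boundary} when the augmented base locus of $\oo(1)$ on $\pr(\Omega_Y)$ lies over the boundary.

\begin{teo}\label{main}
Let $Y$ be a Kummer cover of $\Mb_{g,r}$ of order at least $n$, in any characteristic.
\begin{itemize}
\item[(1)] If $n\geq 6$, then $\Omega_Y$ is nef. If moreover $m\geq 2$ and $Y$ is a projective variety, then $\Omega_Y$ is ample modulo the boundary.
\item[(2)] If $n\geq 7$, every morphism to $Y$ from a smooth projective curve of genus $0$ or $1$ is constant on coarse spaces.
\item[(3)] Suppose that $n\geq 6$ and $m\geq 2$, or that $n\geq 4$ and $g\geq 5$. Let $\phi\colon B\to Y$ be a morphism from a smooth projective curve of genus $b$, with non-zero differential, whose image is not contained in the boundary. Then
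$$\deg\phi^*\kappa\leq 12m^2(2b-2).$$
If $Y$ is a projective variety, a given curve $B$ admits only finitely many such morphisms.
\end{itemize}
\end{teo}

\begin{proof}
We first describe $\phi^*\Omega_Y$ for a morphism $\phi\colon B\to Y$ from a smooth projective curve.

Suppose that the image is not contained in the boundary. Then $\phi$ defines a stable fibration. Since $ds_i=n_i^{-1}s_i\,dq_i/q_i$ for $i\leq l$, Remark \ref{meaning} shows that
\begin{equation}\label{interior}
\phi^*\Omega_Y=\V_a,\qquad a_z=e_z/n_z,
\end{equation}
where $n_z\geq n$ is the exponent attached to the node $z$.

Suppose instead that the image lies in the boundary. After a separable base change, the family is obtained by gluing stable fibrations $f_\mu$ along pairs of sections. Locally, the stratum of $\Mb_{g,r}$ that contains the generic point of $B$ is \'etale over the product of the moduli spaces of the $f_\mu$. The conormal sequence of the corresponding stratum of $Y$ pulls back to
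\begin{equation}\label{boundary}
0\to\bigoplus_j\mathcal N_j\to\phi^*\Omega_Y\to\bigoplus_\mu\V_a(f_\mu)\to 0 .
\end{equation}
Here $j$ runs over the nodes of the generic fibre, and the weights are as in (\ref{interior}). The line bundle $\mathcal N_j$ is locally generated by $ds_j$. Its $n_j$-th power is the product of the cotangent lines of the two sections glued at $j$. Hence $\deg\mathcal N_j\geq 0$. The components of type $(0,3)$ contribute zero to the quotient.

\smallskip
\noindent\emph{Proof of (1).}
Let $Q$ be a quotient line bundle of $\phi^*\Omega_Y$. By (\ref{interior}) and (\ref{boundary}), it receives a non-zero map from some $\mathcal N_j$ or from some $\V_a$. In both cases $\deg Q\geq 0$, in the second by Theorem \ref{quotients}. As $\phi$ is arbitrary, $\Omega_Y$ is nef.

Now let $m\geq 2$ and let $Y$ be a projective variety. On $\pr(\Omega_Y)$ the class $H$ of $\oo(1)$ is nef, and $M=H+\kappa$ is ample. Put $K=12m^2+1$. By (\ref{gap}), $M\cdot\Gamma\leq K\,H\cdot\Gamma$ for every integral curve $\Gamma$ that does not lie over the boundary. Let $W\subseteq\pr(\Omega_Y)$ be a subvariety of dimension $j>0$, not lying over the boundary. Cut $W$ with general members of very ample systems, and pass to the limit in the nef cone. This gives
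$$H^{i}\cdot M^{j-i}\cdot W\leq K\,H^{i+1}\cdot M^{j-i-1}\cdot W\qquad (0\leq i<j).$$
Hence $H^j\cdot W>0$. By Nakamaye's theorem (\cite{Na}, and \cite{CMM} for $p>0$), the augmented base locus of a nef class $H$ is the union of the subvarieties $W$ of positive dimension with $H^{\dim W}\cdot W=0$. So it lies over the boundary.

\smallskip
\noindent\emph{Proof of (2).}
A morphism $B\to Y$ with zero differential factors through the relative Frobenius of $B$. This does not change the genus and divides $\deg\phi^*\kappa$ by $p$. So it is enough to show that $b\geq 2$ when the differential $\phi^*\Omega_Y\to\omega_B$ is not zero.

If the image meets the interior, this follows from (\ref{interior}) and (\ref{gap}), because $L^2>0$. Otherwise, let $\rho\colon B'\to B$ be a separable base change over which (\ref{boundary}) holds. The differential vanishes on the $\mathcal N_j$, so it gives a non-zero map $\V_a(f_\mu)\to\rho^*\omega_B$ for some $\mu$. The moduli map of $f_\mu$ is then not constant, so $L^2>0$ for $f_\mu$. By case (a) or (c) of Theorem \ref{quotients}, $\deg\rho^*\omega_B>0$.

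\smallskip
\noindent\emph{Proof of (3).}
The inequality is (\ref{gap}) with $Q=\omega_B$. As $\kappa$ is ample, the morphisms in question are points of a scheme of finite type. Its tangent space at $\phi$ is $\Hom(\V_a,\oo_B)$, which vanishes by (\ref{gap}). So they are isolated points, and there are finitely many of them.
\end{proof}

\begin{rem}\label{optimal}
The numbers $6$ and $7$ are optimal for every $g\geq 1$. Assume that $p$ does not divide $30$, and let $n$ be $5$ or $6$. The stable model of the universal elliptic curve over the modular curve $X(n)$ is a fibration of type $(1,1)$, all of whose nodes have thickness $n$. If $(g,r)\neq(1,1)$, attach a fixed smooth curve of genus $g-1$ with $r+1$ marked points along the zero section. The resulting map $X(n)\to\Mb_{g,r}$ lifts to the root stack of order $n$. Indeed the thicknesses are divisible by $n$, and the cotangent line of the zero section has degree $n$, so it has an $n$-th root. Now $X(5)$ is rational, so (1) fails for $n=5$. Likewise $X(6)$ is elliptic, so (2) fails for $n=6$.
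\end{rem}

We end with what the method gives when no roots are extracted. Bakker and Grushevsky (\cite{BG}, Theorem 1.1) prove that, over $\C$, the infimum of the numbers $\sigma$ such that $\sigma\lambda-\delta$ is effective on $\Mb_g$ is $O((\log g)^{-2})$.

\begin{prop}\label{levelone}
There is an absolute constant $K$ with the following property. For $g$ large and $k$ arbitrary, there is a proper closed subset $\mathcal Z\subset\mathcal M_g$ such that, if $f$ is a stable fibration of type $(g,0)$ over a curve of genus $b\leq 1$ whose generic fibre $C$ is not in $\mathcal Z$, then the Kodaira-Spencer map $H^0(C,\omega_C)\to H^1(C,\oo_C)$ has rank at most $Kg/\log g$.
\end{prop}

\begin{proof}
As $\kappa=12\lambda-\delta$, the theorem just quoted gives a non-zero section of a multiple of $\kappa-\tau\delta$, where $\tau$ is at least a constant multiple of $(\log g)^2$. The section can be chosen over $\Z$ and not divisible by any prime. It is then non-zero over $k$. Let $\mathcal Z$ be its zero locus, so that $L^2\geq \tau\delta$ for $f$.

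We may assume that the Kodaira-Spencer class is not zero, so that $L^2>0$. As in Corollary \ref{canonical}, it gives a non-zero map $\xi\colon\V_a\to\omega_B$, with all the weights equal to $1$. Since $\deg\omega_B\leq 0$ and $L\cdot D\geq 0$, Theorem \ref{weighted} gives $d^2L^2/m^2\leq\delta$. Hence $d\leq m/\sqrt \tau$, which is less than $m/4$ for large $g$. So $\xi$ vanishes on $H^0(C,\omega_C^2(-D))$ for an effective divisor $D$ of degree $d$. The kernel of the Kodaira-Spencer map then contains $H^0(C,\omega_C(-D))$, which has codimension at most $d$.
\end{proof}

\end{document}
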